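# Dimension reduction in the nuclear norm: beyond the Brinkman–Charikar exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Naor, Pisier and Schechtman found $n$-point subsets of the trace class $\mathsf S_1$ that do not embed with distortion $\alpha$ into any subspace of $\mathsf S_1$ of dimension less than $n^{c/\alpha^2}$. We improve this to $n^{c/(\alpha\log^3\alpha)}$ for every fixed $\alpha\ge2$ and all sufficiently large $n$.

## 1. Introduction

For a Banach space $Y$, let $\mathsf k_n^\alpha(Y)$ be the least $k$ such that every $n$-point subset of $Y$ embeds with bi-Lipschitz distortion $\alpha$ into some $k$-dimensional linear subspace of $Y$.

**Previous results.** Brinkman and Charikar [2] proved $\mathsf k_n^\alpha(\ell_1)\ge n^{c/\alpha^2}$. Naor, Pisier and Schechtman [9] showed that the same sets give
$$\mathsf k_n^\alpha(\mathsf S_1)\ge n^{c/\alpha^2}.$$
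To my knowledge this is still the best lower bound for $\mathsf S_1$. Regev and Vidick [11] proved an exponential lower bound on a different parameter, the size of the matrices, at distortion $1+n^{-O(1)}$. For comparison, $\mathsf k_n^\alpha(\ell_\infty)=n^{\Theta(1/\alpha)}$ for fixed $\alpha$ and large $n$ [3, 7], and a recent preprint [10] obtains dimension $n^{o(1)}$ in $L_p$ for $1<p<\infty$.

**Theorem 1.** There is a universal constant $c>0$ such that for every $\alpha\ge2$ and every $n\ge n_0(\alpha)$,
$$\mathsf k_n^\alpha(\mathsf S_1)\ \ge\ n^{c/(\alpha\log^3\alpha)}.$$

Thus the lower bound on $\liminf_n\log\mathsf k_n^\alpha(\mathsf S_1)/\log n$ rises from order $\alpha^{-2}$ to $\alpha^{-1-o(1)}$, which is the order for $\ell_\infty$ up to logarithms. Equivalently, reduction to dimension $n^{\delta}$ requires distortion $\delta^{-1+o(1)}$, where [9] gives $\delta^{-1/2}$. As in [9], the target is an arbitrary subspace of $\mathsf S_1$.

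The threshold $n_0(\alpha)$ is very large, whereas the bound of [9] holds for all $n$. I do not claim that the new exponent is sharp, or that it holds for $\ell_1$ or for quotients of subsets.

**Outline.** The hard set is a net in a union of subspaces built from commuting Pauli matrices.

- Section 3 gives a linear obstruction. Almost positive, almost consistent linear maps on these subspaces must contract random sign vectors if their common range has small dimension.
- Sections 4 and 5 extract such maps from a nonlinear embedding, at any scale where a certain convex functional of the derivative increases by at most $\Delta$. All errors are linear in $\Delta$, up to logarithms. This linearity is the source of the gain.
- Section 6 finds such a scale among $O(1/\Delta)$ scales.

Several ideas come from earlier work. The obstruction is a quantitative form of the contextuality of Pauli observables [8]. Regev and Vidick [11] deduced operator relations from near-equalities of trace norms. The choice of scale is a coarse differentiation argument, as in [5]. The smoothing, and the lower bound on an averaged derivative, follow [1, 4].

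## 2. Preliminaries

The letter $C$ denotes universal constants. Linear maps and dimensions are over $\mathbb R$. We write $M_N$ for the complex $N\times N$ matrices, with trace norm $\|\cdot\|_1$, Hilbert–Schmidt norm $\|\cdot\|_2$ and operator norm $\|\cdot\|_\infty$. Viewing a complex matrix as a real one doubles its trace norm, so the scalar field in Theorem 1 is immaterial.

We write $H_m$ for the Hermitian $m\times m$ matrices with the *normalized* norm $\|b\|=\|b\|_1/m$. Here $m$ is always a power of $2$, and $H_m\otimes H_{m'}=H_{mm'}$. A *symmetry* is a Hermitian unitary. A unitary $u$ *norms* $A$ if $\operatorname{tr}(uA)=\|A\|_1$. Norming unitaries and other optimizers are chosen measurably. For a contraction $K$, put $K^\flat=(1-K^*K)^{1/2}$.

**Lemma 2.**

(a) Let $A_l\in M_N$, $\sigma_l=\pm1$ and $e=\sum_l\|A_l\|_1$. Suppose that $\sum A_l$ and $\sum\sigma_lA_l$ have trace norm at least $e-\delta$ and are normed by $u$ and $u_\sigma$ respectively. Then
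$$\sum_l\|u^*u_\sigma A_l-\sigma_lA_l\|_1\le3\sqrt{e\delta},\qquad \sum_l\|A_lu_\sigma u^*-\sigma_lA_l\|_1\le3\sqrt{e\delta}.$$

(b) For contractions $K,K'$,
$$\|KAK'^*\|_1+\|K^\flat AK'^\flat\|_1\le\|A\|_1,\qquad \|A-K^\flat A\|_1\le\|KA\|_1.$$

*Proof.* (a) Write $A=v|A|$ with $v$ unitary. For a unitary $u$ we have $\|(uv-1)|A|^{1/2}\|_2^2=2(\|A\|_1-\operatorname{Re}\operatorname{tr}uA)$. Hence
$$\big\|uA-|A|\big\|_1^2\le2\|A\|_1(\|A\|_1-\operatorname{Re}\operatorname{tr}uA).$$
Apply this to $(u,A_l)$ and to $(\sigma_lu_\sigma,A_l)$, and sum using Cauchy–Schwarz. The second inequality follows by taking adjoints.

(b) The columns $\binom{K}{K^\flat}$ and $\binom{K'}{K'^\flat}$ are isometries, and deleting off-diagonal blocks does not increase the trace norm. Also $1-K^\flat=(1+K^\flat)^{-1}K^*K$. ∎

For a finite family of matrices put $\operatorname{Rad}(A_p)=\mathbb E\|\sum_p\varepsilon_pA_p\|_1$, where the $\varepsilon_p$ are independent uniform signs. For a positive semidefinite family $P=(P_p)$ and $\lambda>0$ put
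$$\Gamma_\lambda(P)=\max\Big\{\sum_p\operatorname{tr}M_pP_p:\ 0\le M_p\le1,\ \sum_pM_p\le\lambda\Big\}.$$
We use the noncommutative Khintchine inequality of Lust-Piquard and Pisier [6] in the form
$$\Big|\sum_p\operatorname{tr}B_pA_p\Big|\le C\max\Big\{\Big\|\sum_p B_p^*B_p\Big\|_\infty,\Big\|\sum_p B_pB_p^*\Big\|_\infty\Big\}^{1/2}\operatorname{Rad}(A_p).\tag{1}$$

**Lemma 3.**

(a) For rectangular matrices $b_p,c_p$,
$$\operatorname{Rad}(b_pc_p^*)^2\le\Gamma_1\big((c_pc_p^*)_p\big)\sum_p\|b_p\|_2^2 .$$

(b) For positive $P_p$ and $k\ge1$,
$$\operatorname{Rad}(P_p)\le2^{-k}\sum_p\operatorname{tr}P_p+\sum_{j=1}^k2^{1-j}\Gamma_{4^j}(P).$$

*Proof.* (a) By semidefinite duality there is $\sigma$ with $\sigma\ge c_pc_p^*$ for all $p$ and $\operatorname{tr}\sigma=\Gamma_1$. Then $c_p^*=K_p\sigma^{1/2}$ with contractions $K_p$. Now use Hölder's inequality and $\mathbb E\|\sum\varepsilon_pb_pK_p\|_2^2\le\sum\|b_p\|_2^2$.

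(b) Let $B_p=\mathbb E[\varepsilon_p\operatorname{sign}(\sum_q\varepsilon_qP_q)]$. Then $\operatorname{Rad}(P_p)=\sum\operatorname{tr}B_pP_p$, and $\sum B_p^2\le1$ by Bessel's inequality. Finally,
$$B_p\le2^{-k}+\sum_{j=1}^k2^{1-j}\mathbf 1[B_p>2^{-j}],\qquad \sum_p\mathbf 1[B_p>2^{-j}]\le4^j.\qquad∎$$

## 3. The linear obstruction

Let $d\ge4$ be a power of $2$. The *Pauli strings* in $H_d$ are the $d^2$ tensor products of $1,\sigma_x,\sigma_y,\sigma_z$. They form an orthonormal basis for the normalized trace, and any two of them commute or anticommute.

A *$1$-context* is an ordered pair $(P,Q)$ of distinct, commuting, non-identity Pauli strings. Its algebra is $\operatorname{span}\{1,P,Q,PQ\}$. There are $(d^2-1)(d^2/2-2)\ge d^4/4$ such pairs.

An *$r$-context* $V$ is an $r$-tuple of $1$-contexts. Its algebra $\mathcal A_V\subset H_{d^r}$ is the tensor product of their algebras. This algebra is commutative and has $4^r$ minimal projections, all of equal rank, which we call *atoms*. It contains $4^r$ Pauli strings $R$, related to the atoms $q$ by
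$$R=\sum_q\chi_R(q)\,q,\qquad q=4^{-r}\sum_R\chi_R(q)R,\qquad\chi_R(q)=\pm1.\tag{2}$$
Expectations over contexts, atoms and strings are uniform.

**Lemma 4.** Let $\gamma=1-1/800$. Let $\phi:H_{d^r}\to M_N$ be linear of rank at most $\sqrt d/32$. For each $r$-context $V$, let $M_q^V\ge0$ be indexed by its atoms, with $\sum_qM_q^V\le1$. Then
$$\mathbb E_V\Big|\sum_q\operatorname{tr}M_q^V\phi(q)\Big|\le\gamma^r\,\mathbb E_V\sum_q\|\phi(q)\|_1.$$

*Proof.* By (2), the left side is at most $\mathbb E_V\mathbb E_{R\in\mathcal A_V}\|\phi(R)\|_1$. So it suffices to prove
$$\mathbb E_V\mathbb E_R\|\phi(R)\|_1\le\gamma^r\,\mathbb E_V\mathbb E_q\|\phi(4^rq)\|_1.\tag{3}$$
This follows from the case $r=1$, applied to one tensor factor at a time, because freezing the other factors does not increase the rank.

Let $r=1$, and let $D\ge1$ be the rank. Put
$$M=\|\phi(1)\|_1,\qquad e_V=\sum_q\|\phi(q)\|_1,\qquad \delta_V=\sum_{R\in\mathcal A_V}(e_V-\|\phi(R)\|_1).$$
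Let $u_R$ norm $\phi(R)$. Let $\phi'(\pm R)$ be the radial projection of $\phi(\pm R)$ onto the trace-norm ball of radius $M$.

For $V=(P,Q)$ we have $\|\phi'(PQ)-\phi(PQ)\|_1\le e_V-M\le\delta_V$. By Lemma 2(a), both $u_1^*u_Q\phi(PQ)-\phi(P)$ and $u_1^*u_P\phi(P)-\phi(1)$ have trace norm at most $3\sqrt{e_V\delta_V}$. Therefore
$$\operatorname{Re}\operatorname{tr}\big(u_Pu_1^*u_Q\phi'(PQ)\big)\ge M-6\sqrt{e_V\delta_V}-\delta_V.\tag{4}$$

We now bound the average of the left side from above. Using an Auerbach basis of the range, write $\phi'(R)=\sum_{l\le D}a_l(R)A_l$ with $\|A_l\|_1=1$ and $|a_l|\le M$. The matrix $\hat a_l=\sum_Ra_l(R)R$ satisfies $\|\hat a_l\|_\infty\le\|\hat a_l\|_2\le d^{3/2}M$. By orthonormality of the Pauli strings, the $d^2\times d^2$ matrix
$$\Big(\tfrac1{2d}\operatorname{tr}\hat a_l(PQ+QP)\Big)_{P,Q}$$
also has operator norm at most $d^{3/2}M$. Its entry is $a_l(PQ)$ if $P$ and $Q$ commute, and $0$ otherwise.

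Factoring $A_l$ into two Hilbert–Schmidt unit vectors shows that $\operatorname{tr}(u_Pu_1^*u_QA_l)$ is the inner product of a unit vector depending on $P$ with one depending on $Q$. Hence the sum of the traces in (4) over all commuting pairs has modulus at most $DMd^{7/2}$. At most $3d^2$ commuting pairs are not contexts. So the average over contexts has modulus at most $16DM/\sqrt d\le M/2$.

Let $e=\mathbb Ee_V$ and $\delta=\mathbb E\delta_V$. Since $M\ge e-\delta$, averaging (4) gives $e\le12\sqrt{e\delta}+3\delta$. Thus $\delta\ge e/200$, which is (3). ∎

From now on fix $t=48^2$ and a universal integer $r$ with $4t^{3/2}\gamma^r\le1/8$. Given $k$, the word *context* means $rk$-context, and $L=4^{rk}$ is its number of atoms.

**Proposition 5.** Let $X\subset M_N$ be a subspace with $L\dim X\le\sqrt d/32$, and let $\eta\ge2^{-k}$. On one probability space, let $K,K'$ be random contractions and let $A_V:\mathcal A_V\to X$ be random linear maps, one for each context. Assume that for all $V,V'$, with $p$ ranging over atoms:

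1. $\mathbb E\sum_p\|A_V(p)\|_1\le5$.
2. $\mathbb E\sum_p\big(\|A_V(p)\|_1-\operatorname{Re}\operatorname{tr}KA_V(p)K'^*\big)\le\eta$.
3. $\mathbb E\|K(A_V(g)-A_{V'}(g))K'^*\|_1\le\eta$ for all $g\in\mathcal A_V\cap\mathcal A_{V'}$ with $\|g\|_\infty\le1$.

Then $\mathbb E_V\mathbb E\operatorname{Rad}(A_V(p))\le Ck\eta$.

*Proof.* Below, $\mathbb E$ includes the average over $V$. Put $Z_V=KA_V(\cdot)K'^*$.

*Reduction to a positive family.* Factor $A_V(p)=a_pb_p^*$ with $\|a_p\|_2^2=\|b_p\|_2^2=\|A_V(p)\|_1$. Put $c_p=K'b_p$, and let $e_p$ be the summand in assumption 2. Expanding squares shows that each of
$$\|Ka_p-c_p\|_2^2,\qquad\|a_p-K^*c_p\|_2^2,\qquad\|b_p-K'^*Ka_p\|_2^2$$
is at most $2e_p$. Hence also $\|b_p-K'^*c_p\|_2^2\le8e_p$. Expanding $a_pb_p^*$ around $K^*c_pc_p^*K'$ and using Lemma 3(a) gives
$$\mathbb E\operatorname{Rad}(A_V(p))\le\mathbb E\operatorname{Rad}(c_pc_p^*)+C\sqrt{\eta\,\mathbb E\Gamma_1\big((c_pc_p^*)_p\big)}+C\eta.\tag{5}$$

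Write $V=(V_1,\dots,V_k)$, where each $V_i$ is an $r$-context. Let $P^{(i)}$ be the family indexed by the atoms of $(V_1,\dots,V_i)$, obtained by summing the matrices $c_pc_p^*$ over the remaining coordinates. Put
$$\xi_i=\sup_{\lambda>0}\lambda^{-1/2}\,\mathbb E\Gamma_\lambda(P^{(i)}).$$
Then $\xi_0\le5$. We will show that
$$\xi_i\le\tfrac12\xi_{i-1}+C\eta.\tag{6}$$
This gives $\xi_k\le C\eta$, and the proposition then follows from (5) and Lemma 3(b).

*Approximation by a linear map.* Fix $i$. Condition on the underlying randomness and on all $V_j$ with $j\ne i$, so that only $W=V_i$ varies. From now on $p$ denotes an atom of $(V_1,\dots,V_{i-1})$ and $q$ an atom of $W$. Write $P^{(i)}=(P_{pq})$ and $P^{(i-1)}=(P_p)$. Both families may depend on $W$.

For each Pauli string $R\in H_{d^r}$, fix in advance an $r$-context $W(R)$ whose algebra contains it. Let $V(R)$ be $V$ with $W$ replaced by $W(R)$. Define linear maps $\phi_p$ on $H_{d^r}$ by
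$$\phi_p(R)=Z_{V(R)}(p\otimes R\otimes1).$$
They do not depend on $W$.

Put $E_{pq}=P_{pq}-\phi_p(q)$. We claim that, with $\operatorname{Rad}$ taken over the index $p$,
$$\mathbb E\sum_q\operatorname{Rad}(E_{pq})\le C\eta',\qquad\text{where }\eta'=\eta+\sqrt{\eta\xi_{i-1}}.\tag{7}$$
There are only $4^r=O(1)$ values of $q$. The differences $Z_V(p\otimes q\otimes1)-\phi_p(q)$ contribute $C\eta$, by (2) and assumption 3 applied to $g=\sum_p\varepsilon_p\,p\otimes R\otimes1$. The difference $Z_V(p\otimes q\otimes1)-P_{pq}$ is the sum of $(Ka_{p'}-c_{p'})c_{p'}^*$ over the atoms $p'\le p\otimes q\otimes1$. Arrange the factors in block rows, apply Lemma 3(a), and use $P_{pq}\le P_p$. This contributes $C\sqrt{\eta\xi_{i-1}}$, proving (7).

*Proof of (6).* Fix $\lambda$, and let $M_{pq}$ attain $\Gamma_\lambda(P^{(i)})$. Define
$$Y_p=\sum_qM_{pq},\qquad\Sigma_p=\mathbf 1[Y_p>t],\qquad M'_{pq}=\Sigma_p^\perp M_{pq}\Sigma_p^\perp,\qquad Y'_p=\sum_qM'_{pq},$$
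$$\bar Y_p=\mathbb E_WY'_p,\qquad\Pi_p=\mathbf 1[\bar Y_p>1/t].$$
Then $\sum\Sigma_p\le\lambda/t$, $Y_p'\le t$, $\sum Y_p'\le\lambda$ and $\sum\Pi_p\le t\lambda$. The projections $\Pi_p$ do not depend on $W$.

For $M\ge0$ and a projection $\Pi$ we have $M\le2\Pi M\Pi+2\Pi^\perp M\Pi^\perp$. Using this twice gives $\Gamma_\lambda(P^{(i)})\le2\,\mathrm I+4\,\mathrm{II}+4\,\mathrm{III}$, where
$$\mathrm I=\sum_p\operatorname{tr}\Sigma_pP_p,\qquad\mathrm{II}=\sum_{p,q}\operatorname{tr}M'_{pq}\Pi_pP_{pq}\Pi_p,\qquad\mathrm{III}=\sum_p\operatorname{tr}B_pP_p,$$
and $B_p=\Pi_p^\perp Y_p'\Pi_p^\perp$. By definition, $\mathrm I\le\Gamma_{\lambda/t}(P^{(i-1)})$.

For II, apply Lemma 4 to $\bigoplus_p\Pi_p\phi_p(\cdot)\Pi_p$, whose rank is at most $L\dim X$, and to the matrices $\bigoplus_pM'_{pq}/t$. By (1),
$$\sum_p\|\Pi_pE_{pq}\Pi_p\|_1\le C\sqrt{t\lambda}\operatorname{Rad}(E_{pq}).$$
So (7) lets us replace $P_{pq}$ by $\phi_p(q)$ before applying the lemma, and change back afterwards. We obtain
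$$\mathbb E\,\mathrm{II}\le t\gamma^r\,\mathbb E\Gamma_{t\lambda}(P^{(i-1)})+C\sqrt\lambda\,\eta'.$$

For III, we have $0\le B_p\le t$ and $B_p\le2Y_p'+2t\Pi_p$, so $\sum B_p^2\le4t^3\lambda$. The mean $\bar B_p=\mathbb E_WB_p=\bar Y_p\Pi_p^\perp$ satisfies $0\le\bar B_p\le1/t$ and $\sum\bar B_p\le\lambda$. Moreover
$$P_p=\phi_p(1)+\sum_qE_{pq},\qquad\mathbb E_W\operatorname{tr}(B_p-\bar B_p)\phi_p(1)=0.$$
Hence (1) and (7) give
$$\mathbb E\,\mathrm{III}\le\mathbb E\sum_p\operatorname{tr}\bar B_pP_p+C\sqrt\lambda\,\eta'\le t^{-1}\mathbb E\Gamma_{t\lambda}(P^{(i-1)})+C\sqrt\lambda\,\eta'.$$

Altogether,
$$\xi_i\le(6t^{-1/2}+4t^{3/2}\gamma^r)\xi_{i-1}+C\eta'\le\tfrac14\xi_{i-1}+C\eta'.$$
The arithmetic–geometric mean inequality now gives (6). ∎

## 4. An elliptic identity

Let $\mathcal P\cong\mathbb R^3$ be the space of real symmetric $2\times2$ matrices. Put
$$s_\theta=\cos\theta\,\sigma_z+\sin\theta\,\sigma_x,\qquad y_\theta=1+s_\theta,\qquad\Theta=\{2\pi j/7:0\le j<7\}.$$
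Each $y_\theta$ is twice a rank-one projection. For a function $\varphi$ on $\mathcal P$ write $\varphi_\rho(a)=\rho^{-3}\varphi(a/\rho)$. The next lemma is a form of the ellipticity of the conformal Killing equation in dimension three.

**Lemma 6.** There are Schwartz functions $\varphi$ and $\zeta^\theta$ $(\theta\in\Theta)$ on $\mathcal P$, with $\int\varphi=1$, having the following property. Let $\Psi_\theta:\mathcal P\to M_N$ be a trigonometric polynomial in $\theta$ of degree at most $2$, whose coefficients are Lipschitz $C^1$ functions. Then for all $\rho>0$,
$$(\partial_{y_0}\Psi_\pi)*(\varphi_\rho-\varphi_{2\rho})=\sum_{\theta\in\Theta}(\partial_{y_\theta}\Psi_\theta)*\zeta^\theta_\rho.$$

*Proof.* For $\xi\ne0$, the function $\theta\mapsto\langle\xi,y_\theta\rangle$ has at most two zeros. A trigonometric polynomial $\psi$ of degree at most $2$ with five zeros vanishes identically. So the map $\psi\mapsto(\langle\xi,y_\theta\rangle\psi(\theta))_{\theta\in\Theta}$ is injective, and it has a left inverse depending smoothly on $\xi\ne0$. Thus there are functions $\mu_\theta$, smooth away from $0$, such that for all such $\psi$,
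$$\langle\xi,y_0\rangle\psi(\pi)=\sum_{\theta\in\Theta}\mu_\theta(\xi)\langle\xi,y_\theta\rangle\psi(\theta).$$
Take $\hat\varphi$ smooth, compactly supported and equal to $1$ near $0$. Set $\widehat{\zeta^\theta}(\xi)=\mu_\theta(\xi)(\hat\varphi(\xi)-\hat\varphi(2\xi))$. Taking Fourier transforms proves the identity for $\rho=1$, and scaling gives the general case. ∎

## 5. The estimate at one scale

Let $G_m\in H_m$ be a GUE matrix, normalized by $\mathbb E\operatorname{tr}G_m^2=m$, so that $\mathbb E\|G_m\|\le1$. We use two standard facts. First, $\mathbb E\|G_m\|_\infty\le C$. Second, by Wigner's theorem, the expected Wasserstein-1 distance $\omega_m$ between the spectral distribution of $G_m$ and the semicircle law tends to $0$.

For a linear map $T:H_m\to M_N$ define the seminorm
$$\Phi(T)=\|T(1)\|_1+\mathbb E\|T(G_m)\|_1\le2\|T\|.$$

A *block embedding* of multiplicity $s$ is a map $\kappa:H_\nu\to H_m$ of the form
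$$\kappa(b)=\frac m{\nu s}W(b\otimes1_s)W^*,$$
where $s$ is a power of $2$ and $W:\mathbb C^{\nu s}\to\mathbb C^m$ is an isometry. Block embeddings are isometries and are closed under composition.

Let $U$ be a Haar unitary of size $m$, and write $b^U=UbU^*$. On a tensor product, $U$ acts on the factor $H_m$.

Suppose $\|T\|\le5$, and let $\kappa:H_\nu\to H_m$ be a block embedding. The matrix $b\otimes1_{m/\nu}$ is an average of unitary conjugates of $\kappa(b)$. Also, $b\mapsto\mathbb E\|T(b^U)\|_1$ is convex on $H_m$, and is a $5$-Lipschitz function of the spectral distribution of $b$. Hence
$$\mathbb E\|T(\kappa(1)^U)\|_1\ge\|T(1)\|_1,\qquad\mathbb E\|T(\kappa(G_\nu)^U)\|_1\ge\mathbb E\|T(G_m)\|_1-5(\omega_\nu+\omega_m).\tag{8}$$
Since the semicircle law is symmetric, the second inequality also holds for $\kappa(G_\nu\otimes\sigma_z)$ when $\kappa$ is a block embedding of $H_{2\nu}$.

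**Proposition 7.** Let $0<\Delta\le1/10$, and put
$$k=\lceil\log_2(1/\Delta)\rceil,\qquad L=4^{rk},\qquad\epsilon=\Delta^2/L^2.$$
For every sufficiently large $m'$ there is $m\ge m'$, depending only on $\Delta$ and $m'$, with the following property.

Let $X\subset M_N$ satisfy $L\dim X\le\sqrt d/32$. For each context $V$, let $F_V:H_m\otimes\mathcal A_V\to X$ be $C^1$ and $5$-Lipschitz. Let $T:H_m\to M_N$ be linear with $\|T\|\le5$, and let $x$ be a bounded random element of $H_m\otimes1$. Assume the following for all $V,V'$.

- **(H1)** $\|F_V-F_{V'}\|_1\le1$ on the intersection of the domains.
- **(H2)** $\|\mathbb E_xDF_V(x+w)[b\otimes1]-T(b)\|_1\le\epsilon(1+\|w\|)\|b\|$ for all $w$ and $b$.
- **(H3)** For every value of $x$, every $\|w\|\le1/\epsilon$, every atom $p$ and every block embedding $\kappa:H_{m'}\to H_m$,
$$\Phi\big(b\mapsto DF_V(x+w)[\kappa(b)\otimes Lp]\big)\le\Phi(T)+\Delta.$$
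- **(H4)** For every value of $x$ and all $\|w\|,\|w'\|\le1/\epsilon$,
$$\|F_V(x+w)-F_V(x+w')\|_1\ge\|w-w'\|/\alpha-\epsilon.$$

Then $1/\alpha\le C\Delta\log^2(1/\Delta)$.

*Proof.* Take $m'$ so large that $\omega_\nu\le\Delta$ for all $\nu\ge m'$. Set
$$h=\lceil\Delta^{-2}\rceil,\qquad\nu=2^hm',\qquad\beta=\Big(\frac{\Delta}{h2^h}\Big)^2,\qquad m=2m'\nu^{\lceil5/\beta\rceil}.$$
Put $v=\mathbb E\|T(G_m)\|_1$. Number the atoms of each context by $1,\dots,L$. We use the following independent random objects:

- $x$ and $U$;
- a uniform index $i\in\{1,\dots,h\}$ and a uniform sequence $(\theta_1,\dots,\theta_h)\in\Theta^h$;
- GUE matrices $G,G^1,\dots,G^L\in H_{m'}$.

We will construct maps that satisfy the assumptions of Proposition 5.

**Step 1: there is little cancellation.** For fixed $V$ and $w$ put
$$\mathcal N_w(b)=\mathbb E_{x,U}\sum_p\|DF_V(x+w^U)[b^U\otimes p]\|_1.$$
Let $\kappa$ be a block embedding of $H_{m'}$. Averaging (H3) gives
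$$\mathcal N_w(\kappa(1))+\mathbb E\,\mathcal N_w(\kappa(G))\le\Phi(T)+\Delta+10\epsilon\|w\|.$$
For $\|w\|>1/\epsilon$ this holds trivially, since the left side is at most $10$. By (H2),
$$\mathcal N_w(b)\ge\mathbb E\|T(b^U)\|_1-\epsilon(1+\|w\|)\|b\|.$$
Combining these two inequalities with (8) yields
$$\mathcal N_w(\kappa(1))\le\mathbb E\|T(\kappa(1)^U)\|_1+C(\Delta+\epsilon\|w\|),\tag{9}$$
$$\mathbb E\,\mathcal N_w(\kappa(G))\le v+C(\Delta+\epsilon\|w\|).\tag{10}$$

**Step 2: operators that imitate $1-s_\theta$.** Let $a(s)=\mathbb E\|T(\kappa(\sigma_z)^U)\|_1\in[0,5]$, where $\kappa$ is any block embedding of $H_2$ of multiplicity $s$. By the pigeonhole principle, some $s=m'\nu^j$ with $2\nu s\le m$ satisfies $a(s)-a(\nu s)\le\beta$.

For the rest of the proof fix a block embedding $\kappa:H_\nu\otimes H_2\to H_m$ of this multiplicity $s$. Put
$$T'(b)=T\big(\kappa(b\otimes\sigma_z)^U\big),\qquad b\in H_\nu.$$
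Then $\mathbb E\|T'(e)\|_1=a(s)/\nu$ for each rank-one projection $e$. Also $\mathbb E\|T'(\sigma)\|_1=a(\nu s)$ for each symmetry $\sigma$, including $\sigma=1$.

Let $u_\sigma$ norm $T'(\sigma)$. If $b$ commutes with $\sigma$, diagonalize them simultaneously and apply Lemma 2(a). This gives
$$\mathbb E\|u_1^*u_\sigma T'(b)-T'(\sigma b)\|_1+\mathbb E\|T'(b)u_\sigma u_1^*-T'(\sigma b)\|_1\le C\sqrt\beta\,\|b\|_\infty.\tag{11}$$

Write $H_\nu=H_2^{\otimes h}\otimes H_{m'}$, and let $s^j_\theta$ be $s_\theta$ acting in the $j$th factor. Define contractions
$$K_{j,\theta}=\tfrac13\big(1-\cos\theta\;u_1^*u_{s^j_0}-\sin\theta\;u_1^*u_{s^j_{\pi/2}}\big).$$
We claim that if $b$ commutes with $s^j_\theta$, then
$$\mathbb E\|3K_{j,\theta}T'(b)-T'((1-s^j_\theta)b)\|_1\le C\sqrt\beta\,\|b\|_\infty.\tag{12}$$
For $b=1$ this follows from (11) and linearity. For a symmetry $b$, multiply the case $b=1$ on the right by $u_bu_1^*$ and use (11) twice. In general, $b/\|b\|_\infty$ is a convex combination of symmetries that commute with $s^j_\theta$. This proves (12).

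Applying the same construction to $b\mapsto T'(b)^*$ gives contractions $K'_{j,\theta}$.

**Step 3: compressions that control derivatives.** Define
$$S_j=K^\flat_{j-1,\theta_{j-1}}\cdots K^\flat_{1,\theta_1}\quad(S_1=1),\qquad Q_\theta=K_{i,\theta}S_i,\qquad Q=\tfrac32Q_\pi.$$
Define $Q'_\theta$ and $Q'$ likewise from the $K'_{j,\theta}$. All these operators are contractions, since $\frac32K_{i,\pi}$ is an average of two unitaries. They depend neither on $x$ nor on $V$.

For $a\in\mathcal P$, let $y(a)$ be $y_{\theta_1}\otimes\cdots\otimes y_{\theta_h}$ with the $i$th factor replaced by $a$. Put
$$J(a,b)=\kappa(y(a)\otimes b\otimes\sigma_z)^U,\qquad J=J(y_0,G).$$
Thus $\|J(a,b)\|=\|a\|\|b\|$.

We have $(1-s_\theta)y_\theta=0$ and $(1-s_\pi)y_0=2y_0$. By (12) and Lemma 2(b), each of the at most $h$ factors of $Q$ therefore moves $T(J)$ by at most $C2^h\sqrt\beta$ in expectation. The same holds on the right for $Q'^*$. Hence
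$$\mathbb E\|QT(J)Q'^*-T(J)\|_1\le C\Delta.\tag{13}$$

Next, let $w\in H_m\otimes\mathcal A_V$ be any function of the random objects other than $x$ and $U$. We claim that for $\theta\in\Theta$,
$$\mathbb E\sum_p\big\|Q_\theta\,DF_V(x+w^U)[J(y_\theta,G)\otimes p]\,Q_\theta'^*\big\|_1\le C\Delta+C\epsilon\,\mathbb E\big(\|G\|\|w\|\big).\tag{14}$$

Let $e_l$ be the rank-one eigenprojections of $G$. The matrix $\kappa(y(y_\theta)\otimes G\otimes\sigma_z)$ is a linear combination of the matrices
$$e=\kappa\big(y(y_\theta)\otimes m'e_l\otimes(1\pm\sigma_z)\big),$$
with coefficients that depend only on $G$ and have absolute sum $\|G\|$. Each such $e$ is $m/s$ times a projection of rank $s$. Since $m'$ divides $s$, it is the image of $1$ under a block embedding of $H_{m'}$.

Put $B_p=DF_V(x+w^U)[e^U\otimes p]$. Lemma 2(b), Jensen's inequality and (H2) give
$$\begin{aligned}\mathbb E_x\sum_p\|Q_\theta B_pQ_\theta'^*\|_1&\le\mathbb E_x\sum_p\|B_p\|_1-\Big\|Q_\theta^\flat\Big(\mathbb E_x\sum_pB_p\Big)Q_\theta'^\flat\Big\|_1\\&\le\mathbb E_x\sum_p\|B_p\|_1-\|T(e^U)\|_1+\epsilon(1+\|w\|)\\&\qquad+\|Q_\theta T(e^U)\|_1+\|T(e^U)Q_\theta'^*\|_1.\end{aligned}$$
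After averaging over $U$, (9) bounds the first three terms by $C(\Delta+\epsilon\|w\|)$.

For the last two terms, telescoping gives
$$\sum_{j=1}^h(K_{j,\theta_j}S_j)^*(K_{j,\theta_j}S_j)=\sum_{j=1}^h(S_j^*S_j-S_{j+1}^*S_{j+1})\le1.$$
By a Hilbert–Schmidt factorization of $A$, this implies $\sum_j\|K_{j,\theta_j}S_jA\|_1^2\le\|A\|_1^2$ for every $A$.

Now $\|Q_\theta T(e^U)\|_1$ does not depend on $\theta_i$, and $\theta_i=\theta$ with probability $1/7$. So its mean is at most $7$ times the mean of the same expression with $\theta$ replaced by $\theta_i$. After that replacement, $e$ no longer depends on $i$. Thus, for each fixed $G$, the mean is at most $35/\sqrt h\le35\Delta$. The last term is handled in the same way. This proves (14).

**Step 4: the linear maps.** Identify $z\in\mathbb R^L$ with $\sum_pz_pp\in\mathcal A_V$. Let $z'$ be uniform on $[-\epsilon,\epsilon]^L$, and define the random function
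$$\bar F_V(w)=\mathbb E_{z'}F_V\Big(x+\sum_pJ(y_0,G^p)\otimes p+J\otimes z'+w\Big).$$
Put $\tau=\Delta/L^2$, so that $\epsilon=\Delta\tau$.

The semicircle law has first absolute moment $8/(3\pi)$. By Markov's inequality, with probability at least $1/2$ we therefore have both $\|G\|\ge1/2$ and $\|G\|+L^{-1}\sum_p\|G^p\|\le1/\epsilon$. Let $\varepsilon$ be a sign vector, and suppose that $z$ and $z+\tau\varepsilon$ lie in $[-L\tau,L\tau]^L$. Then (H4) and the Lipschitz bound give
$$\mathbb E\|\bar F_V(J\otimes(z+\tau\varepsilon))-\bar F_V(J\otimes z)\|_1\ge\tau\Big(\frac1{4\alpha}-11\Delta\Big).$$

Write this difference as an integral of derivatives. Average over $\varepsilon$, and over $z$ uniform in $[-(L-1)\tau,(L-1)\tau]^L$. For $0\le u\le\tau$ and fixed $\varepsilon$, the law of $z+u\varepsilon$ has density at most $(1-1/L)^{-L}\le4$ with respect to the uniform law on the larger cube. Hence there is a deterministic $z_V\in[-L\tau,L\tau]^L$ for which the random linear map
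$$A_V(g)=D\bar F_V(J\otimes z_V)[J\otimes g],\qquad g\in\mathcal A_V,$$
satisfies
$$\mathbb E\operatorname{Rad}(A_V(p))\ge\frac1{16\alpha}-3\Delta.\tag{15}$$
These maps take values in $X$. They satisfy assumption 1 of Proposition 5 because $F_V$ is $5$-Lipschitz.

**Step 5: almost positivity.** Fix $z'$ and put $z=z_V+z'$. Its Euclidean norm satisfies $|z|_2\le\Delta$. The corresponding derivative of $F_V$ is taken at the point
$$x+\sum_pJ(y_0,G^p+z_pG)\otimes p.$$
The matrix
$$\tilde G=(1+|z|_2^2)^{-1/2}\Big(G-\sum_pz_pG^p\Big)$$
is GUE. It is uncorrelated with every $G^p+z_pG$, hence independent of that family. Also $\mathbb E\|G-\tilde G\|\le C\Delta$.

Replace $G$ by $\tilde G$ in the direction of differentiation, at a cost of $C\Delta$. Then apply (10), conditionally on the family $(G^p+z_pG)_p$ and on $i,\theta_1,\dots,\theta_h$, to the two block embeddings $b\mapsto\kappa(y(y_0)\otimes b\otimes(1\pm\sigma_z))$. Since $\sigma_z$ is half the difference of $1+\sigma_z$ and $1-\sigma_z$, we get
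$$\mathbb E\sum_p\|A_V(p)\|_1\le v+C\Delta.$$

Let $u$ norm $T(J)$, and set $K=uQ$ and $K'=Q'$. These contractions depend neither on $x$ nor on $V$. By (H2), (13) and the remark after (8),
$$\mathbb E\sum_p\operatorname{Re}\operatorname{tr}KA_V(p)K'^*\ge\mathbb E\|T(J)\|_1-C\Delta\ge v-C\Delta.$$
So assumption 2 holds with error $C\Delta$.

**Step 6: consistency.** Fix $g\in\mathcal A_V\cap\mathcal A_{V'}$ with $\|g\|_\infty\le1$. For $a\in\mathcal P$ put
$$\Psi^V_\theta(a)=Q_\theta\,\bar F_V\big(J\otimes z_V+J(a,G)\otimes g\big)\,Q_\theta'^*,\qquad I_V(\rho)=(\partial_{y_0}\Psi^V_\pi*\varphi_\rho)(0).$$
This is a trigonometric polynomial of degree at most $2$ in $\theta$, and $\partial_{y_0}\Psi^V_\pi(0)=\frac49QA_V(g)Q'^*$. We make three estimates.

*Consecutive scales.* By (14), $\mathbb E\|\partial_{y_\theta}\Psi^V_\theta(a)\|_1\le C(\Delta+\epsilon\|a\|)$ for $\theta\in\Theta$. Lemma 6 then gives
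$$\mathbb E\|I_V(\rho)-I_V(2\rho)\|_1\le C(\Delta+\epsilon\rho).$$

*Small scales.* Because of the average over $z'_p$, the derivative $D\bar F_V(w)[J\otimes p]$ is an average of difference quotients with step $2\epsilon$. It is therefore $(5/\epsilon)$-Lipschitz in $w$. Consequently
$$\mathbb E\big\|I_V(\rho)-\tfrac49QA_V(g)Q'^*\big\|_1\le CL\rho/\epsilon.$$

*Large scales.* The point $x+J(a,G)\otimes g$ lies in both domains. Comparing with the values there, using (H1) and the Lipschitz bound, gives $\mathbb E\|\Psi^V_\pi(a)-\Psi^{V'}_\pi(a)\|_1\le C$ for all $a$. Moving the derivative onto $\varphi_\rho$ yields
$$\mathbb E\|I_V(\rho)-I_{V'}(\rho)\|_1\le C/\rho.$$

Start at $\rho=\Delta\epsilon/L$ and double $\rho$ until it first exceeds $1/\Delta$. This takes $O(k)$ steps. Adding the estimates for $V$ and $V'$ shows that assumption 3 holds with error $Ck\Delta$.

Proposition 5 now applies with $\eta=Ck\Delta\ge2^{-k}$. Together with (15), it gives $1/\alpha\le Ck^2\Delta$. ∎

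## 6. Proof of Theorem 1

**Parameters.** Fix $\alpha\ge2$. Choose $\Delta=c_0/(\alpha\log^2\alpha)$, with a universal $c_0$ so small that the conclusion of Proposition 7 is false. Let $k,L,\epsilon$ be as in that proposition, and put $\ell=\lceil40/\Delta\rceil$. Choose $m_\ell\le\dots\le m_0$ so that the proposition applies with $(m',m)=(m_{j+1},m_j)$ for each $j$. Put $n_*=m_0^2L^\ell$.

**Smoothing.** By John's theorem there is $B=B(n_*)\ge1$ with the following property. Every normed space of dimension at most $n_*$ carries a smooth probability density $\chi$, supported in its unit ball, with $\int|\partial_b\chi|\le B$ and $\int|\partial_b^2\chi|\le B$ for all unit vectors $b$. Fix one such density for each space used below. Write $\mathcal M_\rho g(w)=\mathbb Eg(w+\rho\xi)$, where $\xi$ has density $\chi$. Then
$$\|D\mathcal M_\rho g-D\mathcal M_\rho g'\|\le(B/\rho)\sup\|g-g'\|_1.\tag{16}$$

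Suppose that $\rho\ge4B$ and that $g$ is a Borel function satisfying
$$\|g(w)-g(w')\|_1\le2\|w-w'\|+2.\tag{17}$$
Then $\mathcal M_\rho g$ is smooth and uniformly within $4\rho$ of $g$. It is also $5$-Lipschitz. Indeed, its increments over unit vectors are at most $4$, and its second derivatives in unit directions are at most $4B/\rho\le1$.

Put $\mu=20B/\epsilon$, $\rho_j=\mu^{3(\ell-j)+1}$ and $R=3\ell\rho_0$. All parameters chosen so far depend only on $\alpha$.

**The set.** Let $d$ be a large power of $2$. For contexts $V_1,\dots,V_j$ with $j\le\ell$, put
$$Y(V_1,\dots,V_j)=H_{m_0}\otimes\mathcal A_{V_1}\otimes\cdots\otimes\mathcal A_{V_j}\otimes1\ \subset\ H_{m_0}\otimes H_{d^{rk}}^{\otimes\ell}.$$
Let $\mathcal C$ be the union, over all $(V_1,\dots,V_\ell)$, of a $1$-net of the ball of radius $R$ in $Y(V_1,\dots,V_\ell)$. Up to scaling, $\mathcal C$ is a subset of $\mathsf S_1$. By the volume bound for nets,
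$$|\mathcal C|\le(2R+1)^{n_*}d^{4rk\ell}.\tag{18}$$

**Claim.** If $\mathcal C$ embeds with distortion $\alpha$ into a subspace $X\subset M_N$, then $\dim X>\sqrt d/(32L)$.

Suppose not. Normalize the embedding $f$ so that
$$\|a-b\|/\alpha\le\|f(a)-f(b)\|_1\le\|a-b\|.$$
Extend $f$ to the union of the spaces $Y(V_1,\dots,V_\ell)$ as follows. Project radially onto the ball of radius $R$, move to a nearest point of $\mathcal C$ (breaking ties in a fixed order), and apply $f$. The extension $\tilde f$ satisfies (17). Inside the ball it also satisfies
$$\|\tilde f(a)-\tilde f(b)\|_1\ge(\|a-b\|-2)/\alpha.\tag{19}$$

**Choosing a scale.** A *state of level $j$* consists of:

- contexts $V_1,\dots,V_j$ and atoms $p_1,\dots,p_j$ of their algebras;
- a point $x_*\in Y(V_1,\dots,V_j)$ with $\|x_*\|\le3j\rho_0$;
- a block embedding $\kappa_*:H_{m_j}\to H_{m_0}$.

To a state we associate a function on $H_{m_j}$ and a linear map:
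$$g(b)=\tilde f\big(x_*+\kappa_*(b)\otimes Lp_1\otimes\cdots\otimes Lp_j\otimes1\big),\qquad T=D(\mathcal M_{\rho_j}g)(0).$$
Since $\|Lp\|=1$ for every atom, $g$ satisfies (17). Hence $\|T\|\le5$.

Let $\Phi_j\in[0,10]$ be the supremum of $\Phi(T)$ over the states of level $j$. Some $j<\ell$ has $\Phi_{j+1}\le\Phi_j+\Delta/4$. Fix a state of that level with
$$\Phi_{j+1}\le\Phi(T)+\Delta/2.\tag{20}$$

For each context $V$, define an isometry $\iota:H_{m_j}\otimes\mathcal A_V\to Y(V_1,\dots,V_j,V)$ by
$$\iota(b\otimes a)=\kappa_*(b)\otimes Lp_1\otimes\cdots\otimes Lp_j\otimes a\otimes1.$$
This formula does not depend on $V$. Put $\rho'=\rho_j/\mu$ and $\rho''=\rho_j/\mu^2$, and define
$$g_V(w)=\tilde f(x_*+\iota w),\qquad\hat F_V=\mathcal M_{\rho''}g_V,\qquad F_V(w)=\hat F_V(\rho'w)/\rho',\qquad x=\mu\,\xi\otimes1,$$
where $\xi$ has the chosen density on $H_{m_j}$. Each $F_V$ is smooth, $X$-valued and $5$-Lipschitz. We verify the hypotheses of Proposition 7.

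*(H1).* The functions $g_V$ agree on the intersections of their domains. So the $F_V$ differ there by at most $8\rho''/\rho'\le1$.

*(H2).* The function $b\mapsto\hat F_V(b\otimes1+\rho'w)$ is uniformly within $4\rho''+5\rho'\|w\|$ of $g$. Apply (16) with $\rho=\rho_j$.

*(H3).* Put $w_0=\rho'(x+w)$, so that $\|w_0\|\le2\rho_j$. Put $\iota'(b)=\kappa(b)\otimes Lp$. The linear map in (H3) is $D\hat F_V(w_0)\circ\iota'$. Define
$$g'(w')=\mathbb E\,g_V(w'+\rho_{j+1}\iota'\xi'),$$
where $\xi'$ has the chosen density on $H_{m_{j+1}}$. Then $\sup\|g'-g_V\|_1\le4\rho_{j+1}$. By (16), the map in (H3) differs from $D(\mathcal M_{\rho''}g')(w_0)\circ\iota'$ by at most $4B/\mu\le\Delta/4$ in operator norm.

Interchanging the two averages shows that the latter map is an average of maps associated with states of level $j+1$. Their base points are $x_*+\iota(w_0+w'')$ with $\|w''\|\le\rho''$, and these have norm at most $3(j+1)\rho_0$. Since $\Phi$ is a seminorm, the map in (H3) has $\Phi$-value at most $\Phi_{j+1}+\Delta/2$. By (20), this is at most $\Phi(T)+\Delta$.

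*(H4).* The relevant points $x_*+\iota w_0$ lie in the ball of radius $R$. By (19), the additive error is at most $(2+8\rho'')/\rho'\le\epsilon$.

Proposition 7 now contradicts the choice of $\Delta$. This proves the claim.

**Conclusion.** Suppose that $\mathcal C$ embeds with distortion $\alpha/2$ into a subspace of $\mathsf S_1$. Compressing to the upper-left $N\times N$ corner does not increase the dimension. For large $N$ it changes each of the finitely many distances by a factor less than $2$. So the claim gives the same dimension bound for this subspace.

Given a large $n$, take the largest $d$ for which the right side of (18) is at most $n$, and add arbitrary points to $\mathcal C$ until it has $n$ points. We obtain
$$\mathsf k_n^{\alpha/2}(\mathsf S_1)\ge c(\alpha)\,n^{1/(8rk\ell)}$$
for some $c(\alpha)>0$. Here $r$ is universal, $k\le C\log\alpha$ and $\ell\le C\alpha\log^2\alpha$. Replace $\alpha$ by $2\alpha$, and halve the exponent to absorb the constant for $n\ge n_0(\alpha)$. This proves Theorem 1. ∎
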